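\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S^2}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\e}{\epsilon}
\newcommand{\p}{\partial}

\begin{document}

\title{A note on flat tangent cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a flat tangent cone of a stationary varifold with density at least one need not be unique. Our example is a $2$-varifold in $\R^3$, with real multiplicities, which has three mutually orthogonal planes of multiplicity four among its tangent cones at one point.
\end{abstract}
\maketitle

\S{\bf 1.} Let $V$ be a stationary rectifiable $m$-varifold with density at least one in an open subset of a Euclidean space. Thus $V$ is given by an $m$-rectifiable set $\Sigma$ and a real multiplicity $\vartheta\ge1$, and
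$$
\int_\Sigma \vartheta\,\operatorname{div}_\Sigma Y\,d\mathcal H^m=0
$$
for all compactly supported $C^1$ vector fields $Y$. Allard's compactness and regularity theorems \cite{Al} hold in this class. A tangent cone of $V$ at $x$ is a varifold limit of dilations $(V-x)/\lambda_i$ with $\lambda_i\to0$. It is called \emph{flat} if it is a multiple of $|P|$, the multiplicity one varifold of an $m$-plane $P$.

In \cite{AA}, Allard-Almgren proved that tangent cones are unique when $m=1$. Uniqueness was proved by White \cite{Wh83} for area minimizing $2$-currents, and by Simon \cite{Si} when one tangent cone has multiplicity one and a smooth link. Examples of nonuniqueness were given by Hutchinson-Meier \cite{HM} without stationarity, by Kiselman \cite{Ki} without rectifiability, and by Kol\'a\v r \cite{Ko} without a lower bound on the density. See \cite{DL} for a survey. We are concerned with the following case of the uniqueness problem, which is the one that arises at branch points.

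\medskip
\emph{If one tangent cone of $V$ at $x$ is flat, is it the only tangent cone at $x$? Are the others at least flat?}
\medskip

By \cite{Al}, the answer is yes if the multiplicity of the plane is close to one. For higher multiplicity, positive answers were obtained for integral varifolds under further assumptions. Minter-Wickramasekera \cite{MW} treat stable hypersurfaces without classical singularities of smaller density, and Becker-Kahn, Minter and Wickramasekera \cite{BMW} treat multiplicity two under a topological condition. For related problems and examples, see \cite{BDD,DHLS}.

We will answer both questions in the negative for varifolds with density at least one, in every dimension $m\ge2$ and every positive codimension. Let $G$ be the group of the four matrices $\operatorname{diag}(\pm1,\pm1,1)$, and for $n\in\Sph$ let
\begin{equation}\label{cone}
\mathbf C_n=\sum_{g\in G}|(gn)^\perp| .
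\end{equation}
In general $\mathbf C_n$ consists of four distinct planes, but $\mathbf C_{e_j}=4|e_j^\perp|$ is flat for $j=1,2,3$. Theorem \ref{main} gives a stationary $2$-varifold in the unit ball of $\R^3$, with density at least one, for which \emph{every} $\mathbf C_n$ is a tangent cone at the origin. Its multiplicities are not integers, and we do not decide the questions for integral varifolds.

The example comes from a disc which minimizes a weighted area, where the weight jumps slightly across the coordinate planes. The first variation of the weighted disc is normal to these planes, so it cancels when the mirror images are added. Such reflections are familiar from free boundary problems, see \cite{GJ}. As the scale decreases, the normal of the disc follows a slow gradient flow. The use of such flows goes back to Adams-Simon \cite{AS} and to White's harmonic maps with nonunique tangent maps \cite{Wh92}. The point here is that a generic plane misses two opposite octants. We can change the weight there without destroying stationarity, and so steer the flow.

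\medskip
\S{\bf 2.} We begin with weighted minimal discs. Let $D_r\subset\R^2$ and $B_r\subset\R^3$ be the open balls of radius $r$ about the origin, and let $D=D_1$. A \emph{weight} is an even, lower semicontinuous function $\theta:\R^3\to[1,2]$. Put
$$
\cD_\theta(X)=\int_D\theta(X)|\nabla X|^2,\qquad X\in W^{1,2}(D,\R^3).
$$
We call $X$ \emph{$\theta$-minimal} if it is odd, weakly conformal, and minimizes $\cD_\theta$ among odd maps with the same trace. The next two lemmas use the classical methods of \cite{Co,Mo}.

\begin{lma}\label{exist}
For every weight $\theta$ and every great circle $\Gamma\subset\Sph$ there is a $\theta$-minimal map $X$ whose trace parametrizes $\Gamma$, with $\cD_\theta(X)\le2\pi\sup\theta$.
\end{lma}

\begin{proof}
Minimize $\cD_\theta$ among odd maps whose trace is a continuous, weakly monotone parametrization of $\Gamma$. The flat disc gives the stated bound. These traces send half circles onto half circles, so by the Courant-Lebesgue lemma they are equicontinuous along a minimizing sequence. Since $\theta$ is an increasing limit of continuous functions, $\cD_\theta$ is weakly lower semicontinuous. Hence a minimizer $X$ exists.

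Let $\Phi=\theta(X)X_z\cdot X_z\in L^1(D)$. Reparametrization gives $\operatorname{Re}\int\Phi\,\zeta_{\bar z}=0$ for all odd smooth vector fields $\zeta$ on $\overline D$ tangent to $\p D$. As $\Phi$ is even, this also holds for even $\zeta$. Every $f\in C_c^\infty(D,\mathbb C)$ equals $\zeta_{\bar z}$ for some $\zeta$ tangent to $\p D$: take any smooth solution $\zeta_0$ and add $zh$, where $h$ is holomorphic and $\operatorname{Re}h=-\operatorname{Re}(\bar z\zeta_0)$ on $\p D$. So $\Phi=0$.
\end{proof}

For a $\theta$-minimal map $X$ and $0<r\le1$, define
$$
A(r)=\frac1{\pi r^2}\int_{D_r}\nabla X,\qquad a(r)=\frac{r|A(r)|}{\sqrt2},\qquad
E(r)=\frac{\int_{D_r}|\nabla X-A(r)|^2}{2\pi a(r)^2},
$$
with $E(r)=\infty$ if $a(r)=0$. Then $\int_{D_r}|\nabla X|^2=2\pi a(r)^2(1+E(r))$ when $a(r)>0$. The function $a$ is continuous, it tends to $0$ as $r\to0$, and
\begin{equation}\label{mono}
a(r')\le2a(r)\qquad\text{if }r'\le r\text{ and }E(r)\le1.
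\end{equation}
The rescaled map $X^{(r)}(z)=X(rz)/a(r)$ is minimal for the weight $\theta(a(r)\,\cdot)$. When the columns $A_1,A_2$ of $A(r)$ are independent, let $n(r)$ be the unit vector in the direction of $A_1\times A_2$.

\begin{lma}\label{basic}
There are absolute constants $E_*\in(0,1)$ and $C$ such that the following hold whenever $X$ is $\theta$-minimal and $E(r)\le E_*$.
\begin{enumerate}
\item[(i)] $|A^TA-\frac12|A|^2I|\le CE|A|^2$ at $r$, and $n(r)$ is defined. For $r/8\le r'\le r$ we have $|A(r')-A(r)|\le8\sqrt{E(r)}\,|A(r)|$ and $E(r')\le CE(r)$.
\item[(ii)] $X$ is continuous on $\overline D_{r/2}$, and there $|X(z)-A(r)z|\le CE(r)^{1/10}a(r)$. Moreover $|X|<a(r)$ on $\overline D_{r/2}$ and $|X|\ge a(r)/4$ on $\p D_{r/2}$.
\item[(iii)] If $h$ is the harmonic map on $D_{r/2}$ with the same trace as $X$, then
$$
\sqrt{E(r/8)}\le\tfrac12\sqrt{E(r)}+Ca(r)^{-1}\|\nabla(X-h)\|_{L^2(D_{r/2})}.
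$$
\end{enumerate}
Furthermore, if $\theta\le1+\beta$ on $B_{a(r)}$ for all $r\le1$ and $E(1)+\beta$ is smaller than an absolute constant, then
\begin{equation}\label{decay}
\sqrt{E(r)}\le C\big(r^{1/3}\sqrt{E(1)}+\sqrt\beta\big)\qquad\text{for all }r\le1.
\end{equation}
\end{lma}

\begin{proof}
For (i)--(iii) we may assume $r=a(r)=1$. By conformality the mean of $\nabla X^T\nabla X$ is a multiple of $I$, and it differs from $A^TA$ by $O(E)$. The rest of (i) follows from the definitions.

Consider a disc $D_\rho(z_0)\subset D$ with $z_0=0$ or $\rho\le|z_0|$. We may replace $X$ by its harmonic extension on this disc and on the opposite one. Hence $f(\rho)=\int_{D_\rho(z_0)}|\nabla X|^2$ satisfies $f\le2\rho f'$, and $\rho^{-1/2}f$ is nondecreasing in this range. If $\rho\ge|z_0|$, then $D_\rho(z_0)\subset D_{2\rho}$. Combining the two cases gives $f(\rho)\le C\rho^{1/2}$ for all $|z_0|\le3/4$ and $\rho\le1/8$. By the Dirichlet growth theorem \cite[Theorem 3.5.2]{Mo}, $X$ is bounded in $C^{1/4}(\overline D_{1/2})$. Also $\|X-Az\|_{L^2}\le C\sqrt E$, because $X$ is odd. Interpolation gives the first estimate in (ii), and the others follow if $E_*$ is small.

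Since $h$ is odd, $\nabla h-\nabla h(0)$ is a sum of homogeneous harmonic polynomials of degree at least two. Its mean square on $D_{1/8}$ is at most $4^{-4}$ times that on $D_{1/2}$, and the latter is at most $4E(1)|A(1)|^2$. Together with (i), this gives (iii).

Finally, if $\theta\le1+\beta$ on $B_{a(r)}$, then minimality and (ii) give
$$
\int_{D_{r/2}}|\nabla(X-h)|^2=\int_{D_{r/2}}\big(|\nabla X|^2-|\nabla h|^2\big)\le\beta\int_{D_{r/2}}|\nabla h|^2\le C\beta a(r)^2.
$$
Now \eqref{decay} follows by iterating (iii) and using (i).
\end{proof}

\medskip
\S{\bf 3.} Next we determine how $n(r)$ moves. Let $R$ be the rotation by $\pi/2$ about the $x_3$-axis with $Re_1=e_2$. Let $O_0$ be the union of the open positive octant and its negative, and let $O_k=R^kO_0$. We call the four sets $O_k=O_{k+4}$ \emph{chambers}. Observe that
\begin{equation}\label{miss}
n^\perp\cap\overline{O_k}=\{0\}\qquad\text{if }n\in O_k .
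\end{equation}
A \emph{pattern} is a function $\omega$ which is constant on each chamber, and whose value at any other point $x$ is the least of its values on the chambers with $x$ in their closure. Let $\cS=\Sph\setminus\{\pm e_1,\pm e_2,\pm e_3\}$. For $n\in\cS$, let $U_\omega(n)$ be the mean of $\omega$ over the great circle $n^\perp\cap\Sph$.

Let $\Delta=\{n\in\Sph: n_1,n_2,n_3>0\}$. For $n\in\Delta$, the part of $n^\perp$ where only $x_1$ is negative is the sector spanned by $e_2/n_2-e_1/n_1$ and $e_3/n_3-e_1/n_1$. Its angle is $\ell_1=\arg(n_2n_3+in_1)$. Define $\ell_2,\ell_3$ by permuting the indices. Then
\begin{equation}\label{pot}
\pi U_\omega=\alpha_1\ell_1+\alpha_2\ell_2+\alpha_3\ell_3\quad\text{on }\Delta,
\end{equation}
where $\alpha_1,\alpha_3,\alpha_2$ are the values of $\omega$ on $O_1,O_2,O_3$ respectively. Similar formulas hold in the other octants. So $U_\omega$ is smooth on each open octant of $\Sph$, and extends smoothly from it across its open sides. At $n\in\cS$, the gradient $\nabla U_\omega$ therefore has one or two limiting values. We denote their convex hull by $\p U_\omega(n)$.

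Fix a smooth nonincreasing function $\chi$ on $[0,1]$ which is constant on $[0,1/4]$, vanishes on $[1/2,1]$, and has $\int_0^1\chi\rho\,d\rho=1/2$. We will use the following average of the normal:
$$
\bar n(r)=-\int_0^1n(r\rho)\chi'(\rho)\rho^2\,d\rho .
$$

\begin{lma}\label{local}
Let $\omega$ be a pattern, $\nu\in\cS$ and $\e_i\to0^+$. Let $X_i$ be $\theta_i$-minimal with $a_i(1)=1$, $E_i(1)\to0$ and $n_i(1)\to\nu$. Suppose that for some constants $M,\delta_*>0$ and $c_i$,
\begin{gather*}
\theta_i\le1+M\e_i\quad\text{on }B_1,\\
\theta_i=c_i+\e_i\omega\quad\text{on }\{x:\ \e_i\le|x|<1,\ |x\cdot\nu|\le\delta_*|x|\}.
\end{gather*}
\begin{enumerate}
\item[(i)] We have $\sqrt{E_i(1/8)}\le\frac12\sqrt{E_i(1)}+o(\sqrt{\e_i})$.
\item[(ii)] If $E_i(1)=o(\e_i)$, then $\bar n_i'(1)/\e_i$ is bounded and its limit points lie in $\p U_\omega(\nu)$.
\end{enumerate}
\end{lma}

\begin{proof}
Passing to subsequences, we may assume that $A_i(1)$ converges to a linear isometry $L:\R^2\to\nu^\perp$. Note that $c_i\to1$, and that $g_i=(\theta_i-c_i)/\e_i$ is uniformly bounded on $B_1$.

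(i) Let $h_i$ be as in Lemma \ref{basic}(iii). By minimality,
$$
c_i\int_{D_{1/2}}|\nabla(X_i-h_i)|^2\le\e_i\int_{D_{1/2}}\big(g_i(h_i)|\nabla h_i|^2-g_i(X_i)|\nabla X_i|^2\big).
$$
Both $X_i$ and $h_i$ converge to $L$ uniformly and in $W^{1,2}$ on $D_{1/2}$. For almost every $z$ the point $Lz$ lies in a chamber, so $g_i(h_i)$ and $g_i(X_i)$ converge boundedly almost everywhere to $\omega(Lz)$. Thus the right side is $o(\e_i)$, and Lemma \ref{basic}(iii) applies.

(ii) We drop the index $i$ from $X,\theta,\e,\bar n$, and write $A=A_i(1)$, $E=E_i(1)$ and $\psi=X-Az$. Let $b\perp\nu$ be a unit vector and let $b_i$ be its projection to $n_i(1)^\perp$. Define the skew matrix $\Omega$ by $\Omega x=(n_i(1)\cdot x)b_i-(b_i\cdot x)n_i(1)$. Fix small numbers $\sigma,\delta>0$. The constants below do not depend on them, and $o(\cdot)$ refers to $i\to\infty$. In polar coordinates $z=\rho\hat z$, $\hat z=(\cos\phi,\sin\phi)$, put
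$$
s=\sigma\e,\qquad X^s=\exp(s\chi(\rho)\Omega)X .
$$
This map is odd and equals $X$ outside $D_{1/2}$. Hence $0\le I+II$, where
\begin{align*}
I&=\int_D\theta(X^s)\big(2s\chi'X_\rho\cdot\Omega X+s^2\chi'^2|\Omega X|^2\big),\\
II&=\int_D\big(\theta(X^s)-\theta(X)\big)|\nabla X|^2 .
\end{align*}

To estimate $I$, note that $X_\rho\cdot\Omega X=(\psi_\rho-\psi/\rho)\cdot\Omega(Az+\psi)$. By the divergence theorem $A(\rho)=(\pi\rho)^{-1}\int X\otimes\hat z\,d\phi$, so
$$
A'(\rho)=\frac1{\pi\rho}\int_0^{2\pi}(\psi_\rho-\psi/\rho)\otimes\hat z\,d\phi,\qquad \int_{1/4}^1|A'(\rho)|\,d\rho\le C\sqrt E .
$$
Differentiating $n(\rho)\cdot A_j(\rho)=0$ and using Lemma \ref{basic}(i), we get on $[1/4,1]$
$$
\langle A'(\rho),\Omega A\rangle=n'(\rho)\cdot b_i+O\big(\sqrt E\,|A'(\rho)|\big).
$$
Therefore
$$
\int_D\chi'X_\rho\cdot\Omega X=\pi\int_0^1\chi'\rho^3\langle A'(\rho),\Omega A\rangle\,d\rho+O(E)=-\pi\,\bar n'(1)\cdot b_i+O(E).
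$$
Replacing $\theta(X^s)$ by $1$ in the first term of $I$ costs $O(s\e\sqrt E)$. So
\begin{equation}\label{first}
I=-2\pi s\,\bar n'(1)\cdot b_i+O(s^2)+o(\e^2).
\end{equation}
Since $n'(\rho)\perp n(\rho)$, the same bounds show that $\bar n'(1)\cdot n_i(1)=O(E)=o(\e)$.

To estimate $II$ we use Lipschitz truncation (see \cite[\S6.6.3]{EG}): there is a $\delta$-Lipschitz map $\tilde\psi$ which agrees with $\psi$ outside a set $Z$ of measure at most $C\delta^{-2}E$. Taking the odd part, we may assume that $\tilde\psi$ is odd, so $|\tilde\psi(z)|\le\delta|z|$. Enlarge $Z$ by $D_{2\e}$. Then $|Z|+\int_Z|\nabla X|^2=o(\e)$. On $D_{1/2}\setminus Z$, the maps $X$ and $X^s$ take values in the set where $\theta=c_i+\e\omega$. With $\tilde X=Az+\tilde\psi$ and $\tilde X^s=\exp(s\chi\Omega)\tilde X$ we obtain
\begin{equation}\label{second}
II=\e\int_D\big(\omega(\tilde X^s)-\omega(\tilde X)\big)(2+O(\delta))+o(\e^2).
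\end{equation}

Fix $\rho$ and consider the curves $f^t(\phi)=\rho^{-1}e^{t\Omega}\tilde X(\rho\hat z)$ for $0\le t\le s\chi(\rho)$. For large $i$ they are $C\delta$-close to $L\hat z$ in the Lipschitz norm. Since $\nu\in\cS$, no component of $L\hat z$ vanishes identically. Hence the $j$-th component of $f^t$ is positive on a half circle $(\phi_j(t),\phi_j(t)+\pi)$ and negative on the opposite one. Let $\phi_j^0(t)$ be the corresponding angles for the great circle $e^{t\Omega_0}L\hat z$, where $\Omega_0=\lim\Omega$. Taking difference quotients in the equation $f_j^t(\phi_j(t))=0$, we see that $\phi_j$ is Lipschitz and
$$
\phi_j(t)=\phi^0_j(0)+O(\delta),\qquad \dot\phi_j(t)=\dot\phi_j^0(0)+O(\delta).
$$
In particular, the integrand in \eqref{second} vanishes outside a set of measure $O(s)$.

The mean of $\omega\circ f^t$ is $H(\phi_1,\phi_2,\phi_3)$, where $H$ is a continuous piecewise affine function depending only on $\omega$. It can have a break only where two of the angles agree modulo $\pi$. For a great circle with normal $n$, the value of $H$ is $U_\omega(n)$, and $\sin(\phi_2-\phi_3)$ is a nonvanishing smooth multiple of $n_1$, and similarly for the other pairs. So near $(\phi_j^0(0))_j$ the function $H$ has one affine piece for each octant whose closure contains $\nu$. As $\Omega_0\nu=b$, the derivative of such a piece in the direction $(\dot\phi^0_j(0))_j$ is $v\cdot b$, where $v$ is the limit of $\nabla U_\omega$ at $\nu$ from that octant. With $\mu=\max\{v\cdot b:v\in\p U_\omega(\nu)\}$, it follows that
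$$
\frac d{dt}H(\phi_1(t),\phi_2(t),\phi_3(t))\le\mu+C\delta\quad\text{for almost every }t.
$$
Integrating in $t$ and $\rho$ gives $II\le2\pi s\e(\mu+C\delta)+o(\e^2)$.

Combine this with \eqref{first} and divide by $2\pi s\e$. Letting $i\to\infty$ and then $\sigma,\delta\to0$, we get $\limsup\bar n_i'(1)\cdot b_i/\e_i\le\mu$. Since $b$ is arbitrary and $\p U_\omega(\nu)$ is compact and convex, (ii) follows.
\end{proof}

By a \emph{crossing trajectory} of $\omega$ we mean a continuous curve $\nu:[0,T]\to\cS$ which lies on a coordinate plane at exactly one time $\tau_0\in(0,T)$ and solves $\dot\nu=-\nabla U_\omega(\nu)$ at all other times, and whose two one-sided velocities at $\tau_0$ point strictly to the same side of that plane.

\begin{prop}\label{shadow}
Let $\nu:[0,T]\to\cS$ be a crossing trajectory of a pattern $\omega$, and let $O$ be the chamber containing $\nu(T)$. Let $T'>T$ and $\e_i\to0^+$. Suppose that the weights $\theta_i$ satisfy $\theta_i\le1+M\e_i$ on $B_1$, and that $\theta_i=c_i+\e_i\omega$ on
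$$
\{e^{-T/\e_i}<|x|<1\}\ \cup\ \big(\{e^{-T'/\e_i}<|x|<1\}\setminus\overline O\big).
$$
Let $X_i$ be $\theta_i$-minimal with $a_i(r)\le a_i(1)=1$ for all $r$, $E_i(1)\to0$ and $n_i(1)\to\nu(0)$. Then:
\begin{enumerate}
\item[(i)] $n_i(e^{-\tau/\e_i})\to\nu(\tau)$ uniformly on $[0,T]$.
\item[(ii)] If $a_i(r_i)=e^{-T/\e_i}$, then $n_i(r_i)\to\nu(T)$ and $E_i(r_i)=o(\e_i)$.
\item[(iii)] For large $i$, $X_i(\overline D_{1/2})$ does not meet $\overline O\cap\{|x|=e^{-T/\e_i}\}$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{decay}, $E_i\to0$ uniformly on $(0,1]$. Hence Lemma \ref{basic}(i) gives, uniformly in $r$,
\begin{equation}\label{clock}
\log a_i(r)=(1+o(1))\log r+o(1).
\end{equation}
The same two estimates show that the oscillation of $n_i$ on $[\e_i^2,1]$ is at most $C\sqrt{E_i(1)}+C\sqrt{\e_i}\,|\log\e_i|$, which tends to zero.

Extend $\nu$ as a solution to $[0,T_1]$, where $T<T_1<T'$ and $\nu([T,T_1])\subset O$. Choose $\delta>0$ so that the closed $\delta$-neighborhood of $\nu([0,T_1])$ in $\Sph$ lies in $\cS$, and that of $\nu([T,T_1])$ lies in $O$. Let $\tau_i\le T_1$ be maximal such that $|n_i(e^{-\tau/\e_i})-\nu(\tau)|\le\delta$ on $[0,\tau_i]$.

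Take any radii $r_i\in[e^{-\tau_i/\e_i},1]$. Along a subsequence, $-\e_i\log r_i\to\tau$ and $n_i(r_i)$ converges. The maps $X_i^{(r_i)}$ then satisfy the hypotheses of Lemma \ref{local}. For $\tau<T$ this follows from \eqref{clock}, and for $\tau\ge T$ it follows from \eqref{clock} and \eqref{miss}. Since the $r_i$ were arbitrary, Lemma \ref{local}(i) holds uniformly at all these scales. By iteration,
\begin{equation}\label{small}
\sqrt{E_i(r)}\le Cr^{1/3}+o(\sqrt{\e_i})=o(\sqrt{\e_i})\qquad\text{for }e^{-\tau_i/\e_i}\le r\le\e_i^2 .
\end{equation}

By Lemma \ref{local}(ii), the curves $\tau\mapsto\bar n_i(e^{-\tau/\e_i})$ are uniformly Lipschitz on $[2\e_i|\log\e_i|,\tau_i]$. Also $\bar n_i-n_i\to0$ uniformly. Consider any subsequential limit $\tilde\nu$ of these curves. It starts at $\nu(0)$. By Lemma \ref{local}(ii) again, it solves $\dot{\tilde\nu}=-\nabla U_\omega(\tilde\nu)$ while it is in an open octant. Near the crossing point $\nu(\tau_0)$, all vectors in $-\p U_\omega$ point strictly to the same side of the coordinate plane, so there the corresponding coordinate of $\tilde\nu$ is strictly monotone. By uniqueness for the equation on each side, $\tilde\nu=\nu$. It follows that $\tau_i=T_1$ for large $i$, and that (i) holds on $[0,T_1]$. Now (ii) follows from \eqref{clock} and \eqref{small}.

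For (iii), suppose $|X_i(z_i)|=e^{-T/\e_i}$ and put $r_i=2|z_i|$. By Lemma \ref{basic}(ii) and \eqref{clock}, $-\e_i\log r_i\to T$, so $n_i(r_i)\to\nu(T)$. By Lemma \ref{basic}(ii), the limit points of $X_i(z_i)/|X_i(z_i)|$ lie in $\nu(T)^\perp$. By \eqref{miss} they are not in $\overline O$.
\end{proof}

\medskip
\S{\bf 4.} We now choose the route of the normal. The gradient flow can be integrated explicitly. On $\Delta$, put $y_j=1-n_j^2$. Since $n_1^2+n_2^2n_3^2=y_2y_3$, we have
$$
\nabla\ell_1=\frac{n_1n_2n_3}{y_2y_3}\Big(\frac{2-y_1}{n_1},-\frac{y_2}{n_2},-\frac{y_3}{n_3}\Big),
$$
and similarly for $\ell_2,\ell_3$. So by \eqref{pot}, along $\dot n=-\nabla U_\omega$,
$$
\frac d{dt}\log\frac{y_j}{y_k}=\Pi\,(\alpha_j-\alpha_k),\qquad \Pi=\frac{4n_1n_2n_3}{\pi y_1y_2y_3}.
$$
Let $u=y_1/y_3$ and $v=y_2/y_3$. Then
\begin{equation}\label{sides}
1+v-u=\frac{2n_1^2}{y_3},\qquad1+u-v=\frac{2n_2^2}{y_3},\qquad u+v-1=\frac{2n_3^2}{y_3},
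\end{equation}
and $(u,v)$ identifies $\Delta$ with the region $|u-v|<1<u+v$.

Suppose the value of $\omega$ drops by $d>0$ from $O_1$ to $O_2$, and by $d'>0$ from $O_2$ to $O_3$. Denote the field $-\nabla U_\omega$ on $\Delta$ by $F_{d,d'}$. It is given by
$$
\dot u=d\,\Pi u,\qquad\dot v=-d'\,\Pi v .
$$
By \eqref{sides}, it points strictly into $\Delta$ on the open side $n_2=0$, and strictly out of $\Delta$ on the open side $n_1=0$. Its trajectories lie on the curves $u^qv=\text{const}$, where $q=d'/d$.

Let $\xi,\xi'>1$ with $|\xi-\xi'|<1$. Such a curve joins the point $(\xi-1,\xi)$ of the first side to the point $(\xi',\xi'-1)$ of the second side exactly when $q$ equals
$$
q(\xi,\xi')=\frac{\log\big(\xi/(\xi'-1)\big)}{\log\big(\xi'/(\xi-1)\big)} .
$$
We call the pair $(\xi,\xi')$ \emph{admissible} if $u+v>1$ along this arc, and we then denote the corresponding arc in $\overline\Delta$ by $\gamma(\xi,\xi')$. We need two facts.

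(A) The pair is admissible if $\max(\xi,\xi')\ge2$, because then $u\ge1$ or $v\ge1$ along the arc. So every $\xi>1$ is joined to $2$, in either direction, by a chain of admissible pairs.

(B) Every point $(u_0,v_0)$ of $\Delta$ lies on some $\gamma(\xi,\xi')$. Indeed, for $q=u_0/v_0$ the convex curve $u^qv=u_0^qv_0$ lies above its tangent line $u+v=u_0+v_0$.

An \emph{itinerary} is a sequence $\xi_0,\xi_1,\dots$ whose consecutive pairs are admissible. Given an itinerary and $d_0>0$, put
$$
d_{k+1}=q(\xi_k,\xi_{k+1})d_k,\qquad F_k=(R^k)_*F_{d_k,d_{k+1}},\qquad\gamma_k=R^k\gamma(\xi_k,\xi_{k+1}).
$$
The arc $\gamma_k$ is a trajectory of $F_k$ in $R^k\Delta\subset O_k$, and it ends where $\gamma_{k+1}$ begins. Let $p_k$ be its midpoint. Let $t_k$ be the time needed to go from $p_k$ to $p_{k+1}$, following $F_k$ and then $F_{k+1}$. Since the crossing is transversal, following these fields for time $t_k$ defines a smooth map $\Psi_k$ near $p_k$. Both $\Psi_k$ and $T_k=d_kt_k$ depend only on $\xi_k,\xi_{k+1},\xi_{k+2}$ and $k$ mod $4$.

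Let $\xi_*\in(2,3)$. A \emph{loop} $\cL$ is a finite itinerary $(\xi_0,\dots,\xi_N)$, with $N$ divisible by $4$, which begins with $(2,\xi_*,\frac52,2)$ and ends with $2$. Loops can be concatenated. If $\cL$ is followed by any loop, then $p_0$ and $p_N$ both equal the midpoint $p$ of $\gamma(2,\xi_*)$. The return map $\Psi_\cL=\Psi_{N-1}\circ\dots\circ\Psi_0$ fixes $p$ and depends only on $\cL$. For $\nu$ near $p$, we call the curve traced out in passing from $\nu$ to $\Psi_\cL(\nu)$ the \emph{$\cL$-path} of $\nu$.

The next lemma provides loops which visit given points, and one loop which corrects errors.

\begin{lma}\label{loops}
Let $\nu_1,\nu_2,\dots$ be dense in $\Delta$. There are $\xi_*$, $M_0$ and loops $\cL_0,\cL_1,\dots$ such that:
\begin{enumerate}
\item[(i)] each of the loops has $d_N\le d_0/2$ and $d_0+\dots+d_{N-1}\le M_0d_0$;
\item[(ii)] the eigenvalues of the derivative of $\Psi_{\cL_0}$ at $p$ lie in $(0,1)$;
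\item[(iii)] for $j\ge1$, the $\cL_j$-path of $p$ passes through $\nu_j$.
\end{enumerate}
\end{lma}

\begin{proof}
For fixed $q$, the relation $(\xi-1)^q\xi=\xi'^q(\xi'-1)$ determines $\xi'$ as a function of $\xi$, with derivative
$$
\Lambda=\frac{q/(\xi-1)+1/\xi}{q/\xi'+1/(\xi'-1)} .
$$
For the pair $(3,\frac52)$ we have $q=\log2/\log\frac54<\frac{10}3$, which is equivalent to $\Lambda<1$. For $(\frac52,2)$ we have $q=\log\frac52/\log\frac43<\frac{18}5$, and again $\Lambda<1$. For $(2,\xi_*)$ we have $q\to0$ and $\Lambda\to1$ as $\xi_*\to3$. So we can fix $\xi_*$ such that, along the cycle $(2,\xi_*,\frac52,2)$, the product $Q$ of the three values of $q$ is at most $1/2$ and the product $\Lambda_*$ of the three values of $\Lambda$ is less than $1$.

Let $\cL_0$ be this cycle repeated four times. The map $\Psi_{\cL_0}$ sends trajectories to trajectories, and the induced map on their entry parameters $\xi$ has derivative $\Lambda_*^4$. The derivative of $\Psi_{\cL_0}$ also sends $F_0(p)$ to $F_{12}(p)=Q^4F_0(p)$. So its eigenvalues are $\Lambda_*^4$ and $Q^4$.

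By (A) and (B), there is a chain from $2$ to $2$ containing a pair whose arc passes through $\nu_j$. Add copies of the three-step cycle at both ends, so that the index of this pair and the total length are divisible by $4$. This gives a loop satisfying (iii). Finally, put enough copies of $\cL_0$ in front of it. Then (i) holds with $M_0=2S+1$, where $S=(d_0+\dots+d_{11})/d_0$ for $\cL_0$.
\end{proof}

\medskip
\S{\bf 5.} We can now construct the example. Consider any infinite concatenation of the loops $\cL_j$, and a small $d_0>0$. Put $w_k=\sum_{l\ge k}d_l$. By Lemma \ref{loops}(i),
\begin{equation}\label{tail}
w_k\le2M_0d_k\qquad\text{if a loop begins at the index }k.
\end{equation}
Let $\omega_k$ be the pattern with value $w_l$ on $O_{l+1}$ for $l=k,\dots,k+3$. Then $-\nabla U_{\omega_k}$ equals $F_k$ on $R^k\Delta$ and $F_{k+1}$ on $R^{k+1}\Delta$. Moreover $\omega_k\le\omega_{k-1}$, with equality outside $\overline{O_k}$.

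Let $\rho_0=1/2$ and $\rho_{k+1}=e^{-t_k}\rho_k$. Then $\rho_k\to0$, because $T_k$ has the same value at the beginning of every loop. Define the weight $\theta$ by $\theta(0)=1$ and
$$
\theta(x)=\begin{cases}1+\omega_0(x),&|x|>\rho_1,\\ 1+\omega_k(x),&\rho_{k+1}<|x|\le\rho_k,\quad k\ge1.\end{cases}
$$
Near any point $x\neq0$ outside the sets
$$
Z_k=\overline{O_k}\cap\p B_{\rho_k},\qquad k\ge1,
$$
the weight $\theta$ coincides with a single pattern.

Let $X$ be given by Lemma \ref{exist} with $\Gamma=p^\perp\cap\Sph$, so that $\int_D|\nabla X|^2\le2\pi(1+w_0)$. The trace of $X$ has modulus one and only odd Fourier modes, and the modes $\pm1$ carry the fraction $a(1)^2$ of its squared $L^2$ norm. Hence $\int_D|\nabla X|^2\ge2\pi(3-2a(1)^2)$. It follows that $a(1)=1+O(d_0)$ and $E(1)=O(d_0)$. The range of $A(1)$ is $p^\perp$, so after a reflection of $D$ we may assume $n(1)=p$. By \eqref{decay},
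\begin{equation}\label{global}
E(r)\le Cd_0\le E_*\qquad\text{for all }r\le1,
\end{equation}
provided $d_0$ is small, independently of the concatenation.

Let $r_k$ be the smallest radius with $a(r_k)=\rho_k$. Then $r_k$ decreases to $0$, and $a\le\rho_k$ on $(0,r_k]$. Applying \eqref{decay} to $X^{(r_k)}$ with $\beta=w_k$ shows that
\begin{equation}\label{zero}
E(r)\to0\quad\text{as }r\to0 .
\end{equation}
Since $|a(r)-ra(1)|\le\sqrt{E(1)}\,a(1)$, we also have $r_0\ge1/4$, and so $|n(r_0)-p|\le C\sqrt{d_0}$.

\begin{lma}\label{step}
For each $j\ge0$ there is a compact neighborhood $K_j$ of $p$ with the following property. For every $\eta>0$ there is $\sigma>0$, depending only on $j$ and $\eta$, such that if $\cL_j$ occupies the indices $k,\dots,k+N$, if $n(r_k)\in K_j$, and if $d_k+E(r_k)\le\sigma$, then:
\begin{enumerate}
\item[(i)] $|n(r_{k+N})-\Psi_{\cL_j}(n(r_k))|\le\eta$ and $E(r_{k+N})\le d_k$;
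\item[(ii)] the $\cL_j$-path of $n(r_k)$ lies within distance $\eta$ of $\{n(r):r\le r_k\}$;
\item[(iii)] $X(\overline D_{r_0/2})$ does not meet $Z_{k+1},\dots,Z_{k+N}$.
\end{enumerate}
\end{lma}

\begin{proof}
Choose $K_j$ so small that the $\cL_j$-path of each of its points consists of $N$ crossing trajectories through the same octants as the path of $p$. Suppose the claim fails. Then there is a sequence of counterexamples, possibly with different concatenations, in which $d_k+E(r_k)\to0$ and $n(r_k)$ converges in $K_j$.

Apply Proposition \ref{shadow} to $X^{(r_l)}$, successively for $l=k,\dots,k+N-1$, with
$$
\e=d_l,\qquad\omega=\frac{\omega_l-w_{l+3}}{d_l},\qquad T=d_lt_l,\qquad T'=d_l(t_l+t_{l+1}).
$$
All loops begin in the same way, so $\omega$, $T$, $T'$ and $d_l/d_k$ depend only on $j$ and $l-k$. By \eqref{tail} we may take $M=2M_0d_k/d_l$. Part (ii) of the proposition supplies the hypotheses on $E$ and $n$ for the next value of $l$. We conclude that (i) and (ii) hold far out in the sequence, and that $X(\overline D_{r_l/2})$ misses $Z_{l+1}$ for each $l$. For $r_l/2\le|z|\le r_0/2$, Lemma \ref{basic}(ii), \eqref{mono} and \eqref{global} give $|X(z)|\ge\rho_l/8$. This exceeds $\rho_{l+1}$, since $t_l\to\infty$. So (iii) holds too, a contradiction.
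\end{proof}

\begin{thm}\label{main}
For every $\varepsilon>0$ there is a stationary rectifiable $2$-varifold $V$ in the unit ball of $\R^3$ with the following properties.
\begin{enumerate}
\item[(i)] $V_0\le V\le(1+\varepsilon)V_0$ for some integral varifold $V_0$. In particular, $V$ has density at least one.
\item[(ii)] The tangent cones of $V$ at the origin are exactly the cones $\mathbf C_n$, $n\in\Sph$, of \eqref{cone}. In particular, each of the three coordinate planes, with multiplicity four, is a tangent cone.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Choice of the itinerary.} By Lemma \ref{loops}(ii) there are a norm $\|\cdot\|$ in a chart at $p$, and numbers $\kappa<1$ and $\delta_0>0$, such that $\|\nu-p\|\le\delta_0$ implies $\nu\in K_0$ and $\|\Psi_{\cL_0}(\nu)-p\|\le\kappa\|\nu-p\|$. For $j\ge1$, choose $\delta_j>0$ such that $\|\nu-p\|\le\delta_j$ implies that $\nu\in K_j$, that $\|\Psi_{\cL_j}(\nu)-p\|\le\delta_0/2$, and that the $\cL_j$-path of $\nu$ passes within $1/j$ of $\nu_j$. We use the concatenation
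$$
\cL_0^{N_1}\,\cL_1\,\cL_0^{N_2}\,\cL_2\cdots,
$$
where $\cL_0^N$ denotes $N$ copies of $\cL_0$.

Number its loops by $l=0,1,\dots$. If the $l$-th loop begins at the index $k$, put $x_l=\|n(r_k)-p\|$. As long as Lemma \ref{step} has applied to the earlier loops, we have $d_k+E(r_k)\le C2^{-l}d_0$. Fix $d_0$ so small that $w_0\le\varepsilon$, that $x_0\le\delta_0$, and that Lemma \ref{step} for $\cL_0$ applies under this bound with an error at most $(1-\kappa)\delta_0$ in the norm $\|\cdot\|$. Then there is a sequence $\eta_l\downarrow0$, independent of the $N_j$ and of $X$, with $\eta_0\le(1-\kappa)\delta_0$, such that
$$
x_{l+1}\le\kappa x_l+\eta_l\le\delta_0\qquad\text{if the $l$-th loop is $\cL_0$ and }x_l\le\delta_0.
$$
After $N$ consecutive copies of $\cL_0$, the error is therefore at most $\kappa^N\delta_0+\sum_{l<N}\kappa^{N-1-l}\eta_l$. This tends to zero as $N\to\infty$.

Choose $N_j$ so large that this bound is at most $\delta_j$. Require also that $C2^{-N_j}d_0$ is small enough for Lemma \ref{step} to apply to $\cL_j$ with $\eta\le1/j$ and with an error at most $\delta_0/2$ in the norm. The error after $\cL_j$ is then again at most $\delta_0$. These choices do not depend on $X$. By induction, Lemma \ref{step} applies to every loop. Writing $D'=D_{r_0/2}$, we conclude:
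\begin{enumerate}
\item[(a)] $X(\overline{D'})$ meets none of the sets $Z_k$;
\item[(b)] every point of $\overline\Delta$ is a limit point of $n(r)$ as $r\to0$.
\end{enumerate}

\emph{The varifold.} For a continuous function $f$ of a point and a plane, put
$$
V(f)=\frac12\sum_{g\in G}\int_{D'}f\big(gX,\operatorname{im}(g\nabla X)\big)\,\theta(X)|\nabla X|^2 .
$$
Define $V_0$ in the same way, with $1$ in place of $\theta$. By conformality, $\frac12|\nabla X|^2$ is the Jacobian of $X$. Up to a null set, $D'$ is a countable union of sets on which $X$ is Lipschitz. So by the area formula $V_0$ is integral, $V$ is rectifiable, and (i) holds. We have $|X|\ge1/8$ on $\p D'$ by Lemma \ref{basic}(ii). We will show that $V$ is stationary in $B_{1/8}$, which suffices after a dilation.

Let $Y\in C^\infty_c(B_{1/8},\R^3)$, and let $\bar Y(x)=\sum gY(gx)$, summed over all eight matrices $g=\operatorname{diag}(\pm1,\pm1,\pm1)$. Since $X$ is odd and conformal and $\theta$ is even,
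\begin{equation}\label{var}
\delta V(Y)=\frac12\int_{D'}\theta(X)\langle\nabla X,\nabla(\bar Y\circ X)\rangle .
\end{equation}
The field $\bar Y$ is odd and tangent to each coordinate plane. So its flow $\Phi_s$ is odd and preserves every pattern.

Assume first that $Y$ vanishes near $0$. By (a) and compactness, $\theta(\Phi_s\circ X)=\theta(X)$ on $D'$ for small $|s|$. The map equal to $\Phi_s\circ X$ on $D'$ and to $X$ elsewhere is a competitor for $X$. Differentiating its energy at $s=0$ shows that \eqref{var} vanishes. For general $Y$, cut off radially near $0$. Since $\bar Y(0)=0$, the cut-off fields $\bar Y$ have uniformly bounded gradients, and \eqref{var} vanishes by dominated convergence.

\emph{The tangent cones.} Let $s_i\to0$ be radii with $n(s_i)\to n$. By \eqref{zero} and Lemma \ref{basic}(i), a subsequence of $X^{(s_i)}$ converges in $W^{1,2}_{\rm loc}(\R^2)$ to a linear isometry onto $n^\perp$. Fix $K>1$. On $D_{Ks_i}$ we have $\theta(X)\to1$ uniformly. On $D'\setminus D_{Ks_i}$, Lemma \ref{basic}(ii) and \eqref{mono} give
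$$
|X|\ge a(Ks_i)/8\ge Ka(s_i)/9\qquad\text{for large }i.
$$
As $K$ is arbitrary, $V/a(s_i)\to\mathbf C_n$. Every sequence $\lambda_i\to0$ has a subsequence of the form $a(s_i)$ with such $s_i$. So the tangent cones are exactly the $\mathbf C_n$ for which $n$ is a limit point of $n(r)$ as $r\to0$. Since $\mathbf C_n$ depends only on $(|n_1|,|n_2|,|n_3|)\in\overline\Delta$, (ii) follows from (b).
\end{proof}

Taking the product of $V$ with $\R^{m-2}\times\{0\}$, we obtain:

\begin{cor}
Let $m\ge2$ and $l\ge1$. There is a stationary rectifiable $m$-varifold with density at least one in the unit ball of $\R^{m+l}$ whose tangent cones at the origin include three different flat cones and uncountably many cones which are not flat.
\end{cor}

\begin{remark}
(i) By \cite{AA}, the condition $m\ge2$ cannot be removed.

(ii) All the tangent cones in Theorem \ref{main} are integral, and the multiplicity of $V$ is within a factor $1+\varepsilon$ of an integer. However, the jumps $d_k$ which drive the normal are nonzero and tend to zero. So the construction does not give a stationary integral varifold.
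\end{remark}

\end{document}
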